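# A Banach lattice whose hyperplanes are not isomorphic to Banach lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a separable reflexive Banach lattice $E$ in which no proper closed subspace of finite codimension is isomorphic to a Banach lattice. This solves the hyperplane problem for Banach lattices in the negative. The lattice $E$ is non-atomic, has a unique lattice structure, and every operator on it is a multiplication operator plus a strictly singular one. We also construct a uniformly convex Banach lattice in which no disjoint sequence spans a complemented subspace. Finally, we show that the disjointly non-singular operators need not form an open set.

## 1. Introduction

The *complemented subspace problem* asks whether every complemented subspace of a Banach lattice is isomorphic to a Banach lattice. Casazza, Kalton and Tzafriri [CKT] called it one of the most important problems in the theory. De Hevia, Martínez-Cervantes, Salguero-Alarcón and Tradacete [HMST] answered it negatively, using a space of Plebanek and Salguero-Alarcón [PS]. That counterexample is non-separable, non-reflexive and of infinite codimension. The survey [HT] lists the separable case as open, together with the following special case.

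**Hyperplane problem** [HT, Question 3]. Is every hyperplane of a Banach lattice isomorphic to a Banach lattice?

Gowers' space [G] is a Banach lattice that is not isomorphic to its hyperplanes. It does not help here, because a lattice with an atom has a hyperplane that is a band. A counterexample must be non-atomic, and all lattice structures on its hyperplanes must be excluded.

Our starting point is the Fredholm theory of Banach lattices in [GMM, B]. An operator on a Banach lattice is *disjointly strictly singular* (DSS) if it is not bounded below on the span of any disjoint sequence of nonzero vectors. It is *disjointly non-singular* (DNS) if it is not strictly singular on any such span. Bilokopytov [B] showed that DNS operators closely parallel upper semi-Fredholm operators. We construct non-atomic lattices on which these classes can be described completely, and use the Fredholm index as an obstruction to lattice structures.

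Scalars are real, and $M_g$ denotes multiplication by $g$.

**Theorem A.** *There is a separable reflexive Banach lattice $E$, an ideal of $L_1[0,1]$ containing $L_\infty$, with the following properties.*

1. *Every operator on $E$ is uniquely of the form $M_g+S$, with $g\in L_\infty$ and $S$ strictly singular.*
2. *No infinite-dimensional complemented subspace of $E$ has an unconditional basis.*
3. *If $F$ is a non-atomic Banach lattice and $U:F\to E$ is Fredholm, then $\operatorname{ind}U=0$ and $F$ is lattice isomorphic to $E$.*
4. *No proper closed subspace of finite codimension in $E$ is isomorphic to a Banach lattice. Every Banach lattice isomorphic to $E$ is lattice isomorphic to $E$.*

In particular, the complemented subspace problem has a negative answer for separable reflexive lattices, already in codimension one.

It has also been asked whether every reflexive Banach lattice contains a disjoint sequence with complemented span; see [FHSTT, FHT]. Part 2 shows that it need not. The answer remains negative under uniform convexity.

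**Theorem B.** *There is a separable, non-atomic, uniformly convex Banach lattice $X$ of functions on $[0,1]$ on which every operator is uniquely of the form $M_g+S$, with $g\in L_\infty$ and $S$ DSS. Such an operator is DNS if and only if $g$ is invertible in $L_\infty$. No infinite disjoint sequence of nonzero vectors spans a complemented subspace of $X$.*

González, Martínez-Abejón and Martinón [GMM] asked whether the DNS operators always form an open set. They proved this on $L_p$, and Bilokopytov [B] proved it on order continuous lattices. A short independent argument shows that the general answer is negative.

**Theorem C.** *A Dedekind $\sigma$-complete Banach lattice $F$ is order continuous if and only if the DNS operators form an open subset of $\mathcal L(F,Y)$ for every Banach space $Y$.*

**Sources of the method.** Coding, rapidly increasing sequences and weighted norming sets come from [MR, S, GM1, AD]. The atomic analogue of Theorem A(1) is due to Gowers and Maurey [G, GM2]; see [AA] for the unconditional structure of such spaces. We pass to a diagonal subspace as in [DFJP, AF]. Section 6 adapts the averaging and gluing idea of Johnson and Parrott [JP] from von Neumann algebras.

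**Standard facts.** We use the following without further comment.

- Strictly singular operators form an operator ideal, and adding one to a Fredholm operator gives a Fredholm operator of the same index. A strictly singular operator on an infinite-dimensional space has arbitrarily small norm on suitable infinite-dimensional closed subspaces [LT, I.2.c].
- A Banach lattice containing neither $c_0$ nor $\ell_1$ is reflexive [LT, II.1.c.5]. Reflexive lattices are order continuous.
- A separable order continuous lattice can be represented as an ideal $L_\infty(\nu)\subset F\subset L_1(\nu)$ over a probability space. Simple functions are dense in $F$, and $F^*$ is a space of functions acting by integration [LT, II.1.b.14].

## 2. The space

Let $\mu$ be Lebesgue measure on $[0,1]$. Put $n_0=2$ and, for $j\ge1$,
$$m_j=n_{j-1}^2,\qquad n_j=m_j^2\,n_{j-1}^{\,m_j+1},\qquad \tau_j=2^{-n_j}.$$
Then $m_j\ge4^j$, $n_j\ge2m_j^2$ and $m_{j+1}\ge m_j^2$. For $x\in L_1$ and $k\ge1$ let
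$$\rho_k(x)=2^{-k}\tau_k^{-1}\sup_{\mu(A)\le\tau_k}\int_A|x|.$$
This norm is equivalent to the $L_1$-norm, and $2^{-k}\|x\|_1\le\rho_k(x)\le2^{-k}\|x\|_\infty$.

We work with sequences $z=(z(k))_{k\ge1}$ of functions in $L_1$. The *support* of $z$ is $\{k:z(k)\ne0\}$, and a *block* is a sequence with finite support. Write $z<z'$ if every element of the support of $z$ is less than every element of the support of $z'$. Blocks $z_1,z_2,\dots$ are *successive* if $z_i<z_s$ whenever $i<s$. Let $P_q$ denote restriction to the coordinates $1,\dots,q$. We will use a simple count:

> **(C)** Given $n$ successive blocks and another $N$ successive blocks, at most $n+N$ pairs, one block from each family, have intersecting supports.

Let $\mathcal Q$ be the countable set of blocks whose entries are nonnegative, rational-valued dyadic step functions. For $f\in\mathcal Q$ put $\langle f,z\rangle=\sum_k\int f(k)z(k)$.

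Consider all tuples $s=(j;l_1,f_1,\dots,l_r,f_r)$ with $r\ge0$, $j,l_i\in\mathbb N$ and $f_i\in\mathcal Q$. To each assign an infinite set $\Sigma(s)$ of even integers greater than $j$, so that distinct tuples receive disjoint sets.

Let $K_0,K_1,\dots$ be the smallest subsets of $\mathcal Q$ satisfying the following rules, where $K$ denotes the set of rational convex combinations of elements of $\bigcup_{j\ge0}K_j$.

- If $D$ is a finite union of dyadic intervals with $\mu(D)\le\tau_k$, then $K_0$ contains the block with entry $2^{-k}\tau_k^{-1}1_D$ in place $k$ and zeros elsewhere.
- If $j\ge2$ is even, $n\le n_j$, and $f_1,\dots,f_n\in K$ are successive, then $m_j^{-1}\sum f_r\in K_j$.
- If $j$ is odd and $(l_r,f_r)_{r=1}^{n_j}$ is *$j$-special*, then $m_j^{-1}\sum f_r\in K_j$. Here $j$-special means that the $f_r$ are successive and, for every $r$,
$$f_r\in K_{l_r},\qquad l_r\in\Sigma(j;l_1,f_1,\dots,l_{r-1},f_{r-1}).$$
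- If $f\in K_j$, $g\in\mathcal Q$ and $g\le f$, then $g\in K_j$.

The last rule also holds for $K$. Indeed, if $g\le f=\sum\lambda_if_i$, then $g=\sum\lambda_i(g/f)f_i$, with $0/0=0$. Hence, for $j\ge1$, every element of $K_j$ equals $m_j^{-1}$ times a sum of at most $n_j$ successive elements of $K$. Induction on the construction gives
$$f(k)\le\tau_k^{-1},\qquad \langle f,|z|\rangle\le\sum_{k\in\operatorname{supp}f}\rho_k(z(k))\qquad(f\in K).\tag{1}$$

Define $\|z\|=\sup_{f\in K}\langle f,|z|\rangle$ and, for $j\ge0$,
$$[z]_j=\sup\Big\{\sum_{r=1}^n\langle f_r,|z|\rangle:\ n\le n_j,\ f_1,\dots,f_n\in K\text{ successive}\Big\}.$$
The quantities $[z]_j$ increase with $j$, and $[z]_j\le n_j\|z\|$. Moreover,
$$\sup_k\rho_k(z(k))\le\|z\|\le[z]_j\le\sum_k\rho_k(z(k)),\tag{2}$$
$$\langle f,|z|\rangle\le[z]_l/m_l\qquad(f\in K_l,\ l\ge1).\tag{3}$$
If $l\ge 2$ is even and $z_1,\dots,z_n$ are successive with $n\le n_l$, then
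$$\Big\|\sum z_i\Big\|\ge m_l^{-1}\sum\|z_i\|.\tag{4}$$

The space $Z=\{z:\|z\|<\infty\}$ is a Banach lattice. It is complete by (2) and the lower semicontinuity of the norm under coordinatewise $L_1$-convergence. Also $P_qz\to z$ for every $z\in Z$. Otherwise $z$ would have infinitely many successive restrictions with norms bounded away from zero, contradicting (4), since $n_l/m_l\to\infty$. In particular, $Z$ is separable.

Put $\Delta x=(x,x,\dots)$ and define
$$E=\{x\in L_1:\Delta x\in Z\},\qquad\|x\|=\|\Delta x\|.$$
This is a separable Banach lattice and an ideal of $L_1$, with $\frac12\|x\|_1\le\|x\|\le\|x\|_\infty$. Write $E(A)$ for the band of functions vanishing outside $A$.

If $\|x_i\|_1\to0$, then $\|P_q\Delta x_i\|\to0$ for each $q$, by (2). This gives a gliding hump principle.

> **(G)** Let $x_i\in E$ with $\|x_i\|_1\to0$. Given $q$ and $\eta>0$, for all large $i$ the sequence $\Delta x_i$ is within $\eta$ of its restriction to some finite interval $(q,q']$.

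## 3. Two estimates

**Lemma 1.** *Let $j\ge1$ and $m_j^{-2}\le\theta\le1$. Let $z_1,\dots,z_n$ be successive nonnegative blocks of norm at most $1$. Suppose that*
$$\Big\langle f,\sum_{i\in I}z_i\Big\rangle\le2+\theta|I|$$
*for all $I\subset\{1,\dots,n\}$ and all $f\in K_l$ with $l\ge j$. Then*
$$\Big[\sum z_i\Big]_{j-1}\le\theta n+3n_j/m_j^2.$$

*Proof.* Put $z=\sum z_i$. Start with a sum $\sum_s\langle g_s,z\rangle$ over at most $n_{j-1}$ successive elements of $K$. We majorize it by sums $\sum_s\lambda_s\langle g_s,z\rangle$ with successive $g_s\in K$ and $\lambda_s\le1$. Initially all terms are *unfinished*.

In one round, treat each unfinished term as follows. Since $g_s$ is a convex combination of nonnegative blocks, we can replace it by an element of some $K_l$ whose support is no larger and whose value at $z$ is no smaller. If $l=0$ or $l\ge j$, declare the term finished. Otherwise expand it into at most $n_{j-1}$ successive unfinished terms, each with coefficient $\lambda_s/m_l\le\lambda_s/2$.

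After $m_j$ rounds there are at most $M=n_{j-1}^{m_j+1}=n_j/m_j^2$ terms. Every unfinished term has coefficient at most $2^{-m_j}\le\theta$.

Let $I_s$ be the set of $i$ for which the supports of $z_i$ and $g_s$ meet. A term with $g_s\in K_0$ is at most $1$. Any other finished term is at most $2+\theta|I_s|$, by hypothesis. An unfinished term is at most $\theta|I_s|$. By (C), the total is at most $2M+\theta(n+M)\le\theta n+3M$. ∎

Call successive nonnegative blocks $z_1,\dots,z_{n_j}$ *$j$-rapid* if there are integers $j\le p_1<\dots<p_{n_j}$ such that, for every $i$, we have $[z_i]_{p_i}\le1$ and $z_1,\dots,z_{i-1}$ are supported in $[1,p_i]$.

**Lemma 2.** *Let $(z_i)$ be $j$-rapid and put $y=\frac{m_j}{n_j}\sum z_i$.*

(a) *If $f\in K_l$ with $l\ge j$, then $\langle f,\sum_{i\in I}z_i\rangle\le2+|I|/m_l$ for every $I$.*

(b) *$\|y\|\le[y]_{j-1}\le2$.*

(c) *If $f\in K_l$ with $l\ge1$ and $l\ne j$, then $\langle f,y\rangle\le2/m_{\min(j,l)}$.*

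*Proof.* (a) Each $z_i$ with $p_i\ge l$ contributes at most $1/m_l$, by (3). Let $t$ be the last index with $p_t<l$, if there is one. Then $z_t$ contributes at most $1$. By (2), $[\sum_{i<t}z_i]_l\le p_t\le m_l$, so the earlier blocks together contribute at most $1$.

(b) Part (a) and Lemma 1 with $\theta=1/m_j$ give $[y]_{j-1}\le1+3/m_j\le2$.

(c) For $l<j$ use (b) and (3). For $l>j$, part (a) gives $\langle f,y\rangle\le2m_j/n_j+m_j/m_l\le2/m_j$. ∎

## 4. Flat sequences and reflexivity

Put
$$\mathcal A_j=\{x\in E:[\Delta x]_j\le1,\ \|x\|_1\le1/j\}.$$
These are decreasing solid subsets of the unit ball. A sequence $(x_i)$ is *flat* if $x_i\in\mathcal A_i$ for all $i$. Subsequences of flat sequences are flat.

**Lemma 3.**

(a) *If $y_1,\dots,y_{n_k}\in E$ satisfy $\|y_i\|_1\ge\delta$, then $\|\sum\pm y_i\|\ge2^{-k-1}\delta n_k$ for some choice of signs.*

(b) *The inclusion $E\to L_1$ is strictly singular.*

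(c) *If $T\in\mathcal L(E)$ and $(x_i)$ is flat, then $\|Tx_i\|_1\to0$.*

*Proof.* (a) Partition $[0,1]$ into at most $2^{n_k}=1/\tau_k$ sets on each of which every $y_i$ has constant sign. Refine this to a partition into at most $2/\tau_k$ sets of measure at most $\tau_k$. One of them, say $A$, satisfies $\int_A\sum|y_i|\ge\tau_k\delta n_k/2$. With the signs that the $y_i$ have on $A$, we get $\rho_k(\sum\pm y_i)\ge2^{-k-1}\delta n_k$.

(b) Suppose that $\|y\|_1\ge\delta\|y\|$ on an infinite-dimensional subspace, with $\delta>0$. By Dvoretzky's theorem, this subspace contains $y_1,\dots,y_{n_k}$ of norm at least $1$ with $\|\sum\pm y_i\|\le2\sqrt{n_k}$ for all signs. Since $\sqrt{n_k}\ge4^k$, this contradicts (a) for large $k$.

(c) Otherwise we may assume that $\|Tx_i\|_1\ge\delta>0$ for all $i$. Fix $k$. By (G), we can select $n_k$ indices $i$ and restrictions $z_i$ of $\Delta|x_i|$ that form a $k$-rapid sequence and satisfy $\sum\|\Delta|x_i|-z_i\|\le1$. The selected indices serve as the integers $p_i$. Lemma 2(b) gives $\|\sum\pm x_i\|\le3n_k/m_k$ for all signs. By (a), $2^{-k-1}\delta\le3\|T\|/m_k$, which fails for large $k$. ∎

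**Lemma 4.** *For every $j$, each infinite-dimensional closed subspace $Y\subset E$ contains some $x\in\mathcal A_j$ with $\|x\|\ge1/8$. The space $E$ is reflexive.*

*Proof.* We first use James' blocking argument to prove the following.

*Claim. The span of any infinite sequence $(z_i)$ of successive normalized blocks contains a block $u$ with $\frac12\le\|u\|\le1$ and $[u]_j\le2$.*

Put $N=n_j$. Suppose that $\|v_1+\dots+v_N\|\le N/2$ for all successive normalized $v_1,\dots,v_N$ in the span. Monotonicity of the norm and iteration give $\|\sum_{i\le N^s}z_i\|\le(N/2)^s$. Take $l>j$ even and $s=m_l$. Then $N^s\le n_l$, and (4) yields $2^{m_l}\le m_l$, which is false. So some average $u=N^{-1}\sum v_i$ has norm greater than $1/2$. By (C), $[u]_j\le2$. This proves the claim.

Let $\eta=1/(8n_j)$. By Lemma 3(b) and (G), there are $y_i\in Y$ and successive normalized blocks $z_i$, with $z_i(1)=0$, such that $\sum\|\Delta y_i-z_i\|\le\eta$. The linear map $R:z_i\mapsto y_i$ satisfies $\|\Delta Ru-u\|\le\eta\|u\|$ on the span of the $z_i$. Take $u$ from the claim and put $x=Ru/3$. Then
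$$[\Delta x]_j\le(2+n_j\eta)/3\le1,\qquad\|x\|\ge1/8,\qquad\|x\|_1\le2\rho_1(x)\le\eta\le1/j.$$

Now suppose that $Y$ is isomorphic to $c_0$ or $\ell_1$. Since $R$ is an isomorphic embedding, $(z_i)$ has a normalized block sequence $(w_i)$ equivalent to the unit vector basis of that space. The case of $c_0$ contradicts (4). In the case of $\ell_1$, apply the claim to tails of $(w_i)$. For any $k$ this gives successive $v_1,\dots,v_{n_k}$ in their span, of norm at least $1/4$, such that $(|v_i|)$ is $k$-rapid. Then $\|\sum v_i\|\le2n_k/m_k$, which is impossible for large $k$. Hence $E$ is reflexive. ∎

Thus $E^*$ is an order continuous lattice of functions containing $L_\infty$. Denote its norm by $\|\cdot\|_*$, and note that $\|1_A\|_*\to0$ as $\mu(A)\to0$. For $f\in K$ put $\hat f=\sum_kf(k)$. Then $\hat f(x)=\langle f,\Delta x\rangle$, so $\|\hat f\|_*\le1$.

**Lemma 5.** *Let $\varphi_i\ge0$, $\|\varphi_i\|_*\le1$ and $\mu\{\varphi_i\ne0\}\to0$. Given $q$ and $\eta>0$, for all large $i$ there is $f\in K$ supported in $(q,\infty)$ with $\|\varphi_i-\hat f\|_*\le\eta$.*

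*Proof.* The norm closure of $\{\hat g:g\in K\}$ is convex. Given $x\in E$, approximate $\{x>0\}$ by finite unions $D$ of dyadic intervals. Since $1_Dg\in K$ whenever $g\in K$, we get
$$\sup_{g\in K}\hat g(x)\ge\|x^+\|\ge\varphi_i(x).$$
By reflexivity and the Hahn–Banach theorem, $\varphi_i$ lies in that closure.

Choose $g\in K$ with $\|\hat g-\varphi_i\|_*\le\eta/3$. With $C=\sum_{k\le q}\tau_k^{-1}$, estimate (1) gives
$$0\le\widehat{P_qg}\le C\,1_{\{\varphi_i\ne0\}}+|\hat g-\varphi_i|.$$
For large $i$ the right side has norm at most $2\eta/3$. Take $f=g-P_qg$. ∎

## 5. The operators on $E$

The next proposition is the only place where the coding is used.

**Proposition 6.** *Let $(u_i)$ be a nonnegative flat sequence, and let $(\varphi_i)$ be as in Lemma 5, with $\varphi_i(u_i)=0$ for every $i$. For each $\varepsilon>0$ there are finitely supported nonnegative scalar sequences $(a_i)$ and $(b_i)$ with*
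$$\sum a_ib_i=1,\qquad\Big\|\sum a_iu_i\Big\|\le\varepsilon,\qquad\Big\|\sum b_i\varphi_i\Big\|_*\le2.$$

*Proof.* Fix an odd $j$ with $9/m_j\le\varepsilon$, and put $n=n_j$. We construct $l_r,f_r,y_r$ for $r=1,\dots,n$.

At stage $r$, choose $l_r\in\Sigma(j;l_1,f_1,\dots,l_{r-1},f_{r-1})$ larger than the previous $l$'s and so large that all blocks already chosen are supported in $[1,l_r-1]$. Put $\eta_r=1/(n\,n_{l_r})$.

Apply (G) and Lemma 5 together $n_{l_r}$ times. Each time take $q$ beyond all supports chosen so far, and take the index $i$ larger than $q$, $l_r$ and all earlier indices. We obtain a set $J_r$ of $n_{l_r}$ indices and, for each $i\in J_r$, a block $z_i$ and an element $g_i\in K$ with
$$0\le z_i\le\Delta u_i,\qquad\|\Delta u_i-z_i\|\le\eta_r,\qquad\|\varphi_i-\hat g_i\|_*\le\eta_r.$$
The blocks $z_i$ and $g_i$ are supported in a common interval, and these intervals are successive. The sequence $(z_i)_{i\in J_r}$ is $l_r$-rapid. Also $\langle g_i,z_i\rangle\le\hat g_i(u_i)\le\eta_r$. Put
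$$y_r=\frac{m_{l_r}}{n_{l_r}}\sum_{i\in J_r}z_i,\qquad f_r=\frac1{m_{l_r}}\sum_{i\in J_r}g_i\in K_{l_r}.$$
Then $\langle f_r,y_r\rangle\le1/n$, and
$$\Big\|y_r-\frac{m_{l_r}}{n_{l_r}}\sum_{i\in J_r}\Delta u_i\Big\|\le\frac1n,\qquad\Big\|\hat f_r-\frac1{m_{l_r}}\sum_{i\in J_r}\varphi_i\Big\|_*\le\frac1n.\tag{5}$$

The resulting sequence $(l_r,f_r)$ is $j$-special. By Lemma 2(b), $(y_r/2)$ is $j$-rapid, with $p_r=l_r-1$. We verify the hypothesis of Lemma 1 for $(y_r/2)$ with $\theta=m_j^{-2}$. For $f\in K_l$ with $l>j$, it follows from Lemma 2(a).

Let $f\in K_j$. Then $f\le m_j^{-1}\sum f'_r$ for some $j$-special sequence $(l'_r,f'_r)$. Let $t$ be the largest $r$ with $l'_r=l_r$, or $0$ if there is none. Because the sets $\Sigma(\cdot)$ are disjoint, $l'_r=l_s$ forces $r=s\le t$, and $f'_r=f_r$ for $r<t$. Split the terms $\langle f'_r,y_s\rangle$ into three groups.

- The terms with $r=s<t$ sum to at most $1$.
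- The term with $r=s=t$, if present, is at most $2$.
- Every other term has $l'_r\ne l_s$, and both numbers exceed $j$. By Lemma 2(c), it is at most $2/m_{j+1}=2/n^2$.

Thus $\langle f,\sum y_s\rangle\le5/m_j\le2$, and the hypothesis holds. Lemma 1 gives $\|\sum y_r\|\le8n/m_j^2$.

For $i\in J_r$ put
$$a_i=\frac{m_jm_{l_r}}{n\,n_{l_r}},\qquad b_i=\frac1{m_jm_{l_r}},$$
and put $a_i=b_i=0$ for the remaining $i$. Then $\sum a_ib_i=1$. By (5),
$$\Big\|\sum a_iu_i\Big\|\le\frac{m_j}n\Big(\frac{8n}{m_j^2}+1\Big)\le\frac9{m_j}.$$
Since $m_j^{-1}\sum f_r\in K$, estimate (5) also gives $\|\sum b_i\varphi_i\|_*\le1+1/m_j\le2$. ∎

Every abelian group has an invariant mean. A bounded family $(T_h)$ of operators into a reflexive space, indexed by such a group, therefore has a mean $\overline T$, defined by $x^*(\overline Tx)=\operatorname{mean}_hx^*(T_hx)$. It satisfies $\|\overline Tx\|\le\sup_h\|T_hx\|$. From now on $1_B$ also denotes multiplication by $1_B$.

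**Lemma 7.** *Let $Y$ be a reflexive Banach lattice that is an ideal of $L_1$ containing $L_\infty$. For every $T\in\mathcal L(Y)$ there is $g\in L_\infty$ such that*
$$\|(T-M_g)x\|\le4\sup_B\|1_BT1_{B^c}x\|\qquad(x\in Y).$$

*Proof.* Let $D$ be the mean of $M_hTM_h$ over the group of measurable functions $h$ with values $\pm1$. By invariance, $D$ commutes with every $M_h$, hence with every $1_B$. Put $g=D1$. Then $Ds=gs$ for all simple functions $s$. Thus $|g|\le\|D\|$ almost everywhere, and $D=M_g$. For $h=1_B-1_{B^c}$ we have
$$T-M_hTM_h=2(1_BT1_{B^c}+1_{B^c}T1_B).$$
Taking the mean gives the estimate. ∎

**Proposition 8.** *Let $T\in\mathcal L(E)$ and let $g$ be given by Lemma 7. Then $(T-M_g)x_i\to0$ for every flat sequence $(x_i)$.*

*Proof.* The sets $\mathcal A_i$ are solid. By Lemma 7, it therefore suffices to show that $\|1_{B_i}Tx_i\|\to0$ whenever $(x_i)$ is flat and $x_i$ vanishes on $B_i$.

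Suppose, after passing to a subsequence, that these norms exceed $2\delta>0$. Put $C_i=B_i\cap\{|Tx_i|>\delta\}$. Then $\mu(C_i)\to0$ by Lemma 3(c). Since $\|\cdot\|\le\|\cdot\|_\infty$, we also have $\|1_{C_i}Tx_i\|>\delta$. Choose $\psi_i$ in the unit ball of $E^*$, vanishing outside $C_i$, with $\psi_i(Tx_i)>\delta$.

Apply Proposition 6 to $u_i=|x_i|$ and $\varphi_i=|\psi_i|$. Averaging over independent signs $\sigma_i$ gives
$$\delta\le\sum a_ib_i\psi_i(Tx_i)=\mathbb E\Big(\sum\sigma_ib_i\psi_i\Big)\Big(T\sum\sigma_ia_ix_i\Big)\le2\varepsilon\|T\|.$$
Since $\varepsilon$ is arbitrary, this is a contradiction. ∎

**Proof of Theorem A(1).** By Lemma 4, every infinite-dimensional closed subspace contains a flat sequence with norms at least $1/8$. Hence $T-M_g$ is strictly singular. A nonzero multiplication operator is bounded below on some band $E(A)$ with $\mu(A)>0$, so it is not strictly singular. This gives uniqueness. ∎

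Write $g=d(T)$. Then $d:\mathcal L(E)\to L_\infty$ is a unital algebra homomorphism whose kernel is the ideal of strictly singular operators. By Proposition 8,
$$Sx_i\to0\quad\text{whenever }S\in\mathcal L(E)\text{ is strictly singular and }(x_i)\text{ is flat}.\tag{6}$$
Applying (6) to rank-one operators shows that flat sequences are weakly null.

**Proof of Theorem A(2).** Suppose that $(e_n)$ is an unconditional basis of an infinite-dimensional complemented subspace. For $I\subset\mathbb N$ there are projections $R_I$ of $E$ onto the closed span of $\{e_n:n\in I\}$, with $R_IR_J=R_{I\cap J}$. The idempotent $d(R_I)$ is zero exactly when $I$ is finite. An uncountable family of infinite sets with pairwise finite intersections then yields uncountably many sets of positive measure in $[0,1]$ with pairwise null intersections. This is impossible. ∎

## 6. Rigidity of the lattice structure

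**Proof of Theorem A(3).** Since $U$ is Fredholm, $F$ is separable and reflexive. Represent $F$ on a probability space $(\Omega,\nu)$, which is non-atomic because $F$ is. Sets are taken modulo null sets. Choose $V:E\to F$ such that $UV-I$ and $VU-I$ have finite rank.

For measurable $B\subset\Omega$, the function $d(U1_BV)$ is an idempotent. Write it as $1_{\pi B}$. Since $d$ is a unital homomorphism that vanishes on finite-rank operators, $\pi$ is a Boolean homomorphism between the measure algebras. We do not assume that it preserves countable unions.

The operator
$$S_B=1_BV-V1_{\pi B}:E\to F$$
differs from $V(U1_BV-1_{\pi B})$ by a finite-rank operator, so it is strictly singular. Also $S_B-VUS_B$ has finite rank. Applying (6) to $US_B$, and using that flat sequences are weakly null, we obtain
$$S_Bx_i\to0\quad\text{for each fixed }B\text{ and each flat }(x_i).\tag{7}$$

If $A\subset\pi B$, then $1_{B^c}V$ agrees with $S_{B^c}$ on $E(A)$, so it is strictly singular there. Apply Lemma 4 in a subspace of $E(A)$ on which this operator is small. This gives the following.

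> **(L)** If $\mu(A)>0$, $A\subset\pi B$ and $i\ge1$, there is $x\in E(A)\cap\mathcal A_i$ with $\|x\|\ge1/8$ and $\|1_{B^c}Vx\|\le1/i$.

*Step 1. If $\mu(A)>0$, there are disjoint sets $B_1,B_2,\dots\subset\Omega$ with $\mu(A\cap\pi B_i)>0$ for all $i$.*

It suffices to show that every set $A$ of positive measure is split by some $\pi B$ into two sets of positive measure. One then repeats the splitting in $A\setminus\pi B$, and so on.

Suppose that $A$ cannot be split. Then $\mathcal U=\{B:A\subset\pi B\}$ is an ultrafilter. By repeated halving, it contains a decreasing sequence $(D_i)$ with $\nu(D_i)\to0$. By (L), there is a flat sequence $(x_i)$ in $E(A)$ with $\|x_i\|\ge1/8$ and $1_{D_i^c}Vx_i\to0$. By order continuity of $F$, we may pass to a subsequence of the pairs $(D_i,x_i)$ so that also $1_{D_{i+1}}Vx_i\to0$. With $C_i=D_i\setminus D_{i+1}$, we then have
$$Vx_i-1_{C_i}Vx_i\to0.$$

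One of the disjoint sets $\bigcup C_{2i}$ and $\bigcup C_{2i+1}$ is not in $\mathcal U$. Call it $C$. Then $A\cap\pi C$ is null, so $1_CVx_i=S_Cx_i\to0$ by (7). Hence $Vx_i\to0$ along the even or the odd indices. But $x_i-UVx_i\to0$ by (6), contradicting $\|x_i\|\ge1/8$.

*Step 2. If $\mu(A)>0$, there is a flat sequence $(x_i)$ in $E(A)$ with $\|x_i\|\ge1/8$ and $\sup_B\|S_Bx_i\|\to0$.*

Take the sets $B_i$ from Step 1. By (L), choose $x_i\in E(A\cap\pi B_i)\cap\mathcal A_i$ with $\|x_i\|\ge1/8$ and $\|1_{B_i^c}Vx_i\|\le1/i$.

Let $(D_i)$ be any sequence of measurable sets, and put $D=\bigcup_i(D_i\cap B_i)$. Since $D\cap B_i=D_i\cap B_i$, we have $1_{\pi D}x_i=1_{\pi D_i}x_i$. Therefore
$$\|S_{D_i}x_i-S_Dx_i\|=\|(1_{D_i}-1_D)Vx_i\|\le\|1_{B_i^c}Vx_i\|\le1/i.$$
By (7), $S_{D_i}x_i\to0$. The sets $D_i$ were arbitrary, so the suprema tend to zero.

*Step 3. A strictly singular perturbation of $V$ intertwines the band projections exactly.*

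For $h=1_B-1_{B^c}$ put $h'=1_{\pi B}-1_{(\pi B)^c}$. The map $h\mapsto h'$ is a group homomorphism. Let $W$ be the mean of the operators $M_hVM_{h'}$. Invariance gives $M_hWM_{h'}=W$, that is,
$$1_BW=W1_{\pi B}\quad\text{for all }B.\tag{8}$$
Since $M_hVM_{h'}-V=-2M_hS_B$, we have
$$\|(W-V)x\|\le2\sup_B\|S_Bx\|\qquad(x\in E).$$

Let $g=d(U(W-V))$, and suppose that $|g|\ge c>0$ on a set $A$ of positive measure. The sequence from Step 2 satisfies $U(W-V)x_i\to0$ and $\|gx_i\|\ge c/8$. This contradicts Proposition 8. So $g=0$, and $U(W-V)$ is strictly singular. Composing with $V$ shows that $W-V$ is strictly singular. Hence $W$ is Fredholm and
$$\operatorname{ind}W=\operatorname{ind}V=-\operatorname{ind}U.$$

*Step 4. $W$ is invertible.*

Suppose that $0\ne x\in\ker W$. Apply Step 1 to $A=\{x\ne0\}$. By (8), the vectors $1_{\pi B_i}x$ are infinitely many nonzero disjoint elements of $\ker W$. This is impossible, since $W$ is Fredholm.

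Suppose that $0\ne y^*\in F^*$ annihilates the range of $W$. By (8), so does every $1_By^*$. Since $\nu$ is non-atomic, these functionals span an infinite-dimensional space. This is also impossible. Hence $W$ is invertible and $\operatorname{ind}U=0$.

Finally, put $w=W^{-1}1$ and choose a measurable function $s$ with values $\pm1$ such that $sw=|w|$. Let $R=M_sW^{-1}$, an isomorphism of $F$ onto $E$. By (8), $R1_B=1_{\pi B}|w|$ for every $B$. Thus $|Ry|=R|y|$ for simple $y$, and by density for all $y\in F$. So $R$ is a lattice isomorphism. ∎

**Proof of Theorem A(4).** Let $U$ be an isomorphism of a Banach lattice $F$ onto a closed subspace of $E$ of finite codimension $k\ge0$. Then $F$ is separable and reflexive. The band generated by its atoms has an unconditional basis and is complemented in $F$. Its image is therefore complemented in $E$, so it has finite dimension $a$ by part 2.

The complementary band $F_0$ is non-atomic, and $U|_{F_0}:F_0\to E$ is Fredholm of index $-(k+a)$. By part 3, $k=a=0$ and $F$ is lattice isomorphic to $E$. ∎

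## 7. A uniformly convex example

Let $X$ be the Calderón product $E^{1/4}L_9^{3/4}$. Explicitly, $\|x\|_X$ is the infimum of the $\lambda>0$ for which
$$|x|\le\lambda u^{1/4}w^{1/12}\quad\text{for some }u,w\ge0\text{ with }\|u\|\le1,\ \|w\|_1\le1.$$
Its complexification is a complex interpolation space between the complexifications of $E$ and $L_9$ [C]. Since $L_9$ is uniformly convex, so is $X$ [CR]. By the duality theorem for Calderón products [C, Lo], $\|\psi\|_{X^*}$ is the infimum of the $\lambda>0$ for which
$$|\psi|\le\lambda\varphi^{1/4}v^{2/3}\quad\text{for some }\varphi,v\ge0\text{ with }\|\varphi\|_*\le1,\ \|v\|_1\le1.$$
The lattice $X$ is separable, $\|x\|_X\le\|x\|_\infty$, and $X\subset L_3$ by Hölder's inequality.

If the $x_i$ are disjoint, $|x_i|\le u_i^{1/4}w_i^{1/12}$ and $a_i,\lambda_i\ge0$, then pointwise
$$\Big|\sum\pm a_i^{1/4}\lambda_i^{1/12}x_i\Big|\le\Big(\sum a_iu_i\Big)^{1/4}\Big(\sum\lambda_iw_i\Big)^{1/12}.\tag{9}$$
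The same inequality holds with $2/3$ in place of $1/12$.

In particular, a sum of $n$ disjoint vectors from the unit ball of $X$ has norm at most $n^{1/3}$. Let $T\in\mathcal L(X)$ and let $(x_i)$ be bounded and disjoint. For some constant $C$ and all finite sets $I$,
$$\sum_{i\in I}\|Tx_i\|_2^2=\mathbb E\Big\|T\sum_{i\in I}\sigma_ix_i\Big\|_2^2\le C|I|^{2/3}.$$
It follows that
$$\|Tx_i\|_2\to0.\tag{10}$$

Let $\mathcal B_j$ be the set of $x$ such that $|x|\le u^{1/4}w^{1/12}$ for some $u,w\ge0$ with $u\in\mathcal A_j$ and $\|w\|_1\le1$. These sets are solid and decreasing.

**Lemma 9.** *For every $j$, the linear span of any normalized disjoint sequence $(e_i)$ in $X$ contains some $x\in\mathcal B_j$ with $\|x\|_X\ge1/8$.*

*Proof.* Put $N=n_j$. For each nonempty finite $I\subset\mathbb N$, let $y_I$ be the normalization of $\sum_{i\in I}e_i$. Fix a factorization $|y_I|\le2u_I^{1/4}w_I^{1/12}$, where the factors are nonnegative, have norm at most $1$ in $E$ and $L_1$ respectively, and vanish where $y_I$ does. Then $\|u_I\|_1\le\|1_{\{y_I\ne0\}}\|_*\to0$ as $\min I\to\infty$.

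Likewise choose $\psi_i\in X^*$ with $\psi_i(e_i)=1/2$ and $|\psi_i|\le\varphi_i^{1/4}v_i^{2/3}$, where $\|\varphi_i\|_*\le1$, $\|v_i\|_1\le1$, and all three functions vanish where $e_i$ does.

After passing to a subsequence and relabelling, there are integers $q_0<q_1<\cdots$ such that:

- for every $I$, we have $\|u_I\|_1\le1/j$, and $\Delta u_I$ is within $1/N$ of its restriction to $(q_{\min I-1},q_{\max I}]$;
- for every $i$, we have $\|\varphi_i-\hat f_i\|_*\le2^{-i}$ for some $f_i\in K$ supported in $(q_{i-1},q_i]$.

Indeed, given $q_{i-1}$, choose the next index so large that Lemma 5 applies and $\|P_{q_{i-1}}\Delta u_I\|\le1/(2N)$ for all $I$ starting at or after that index. Then choose $q_i$ beyond the support of $f_i$, and so large that $\|\Delta u_I-P_{q_i}\Delta u_I\|\le1/(2N)$ for the finitely many sets $I$ of indices already selected.

Given $I_1<\dots<I_N$, put $y=N^{-1/3}\sum_ky_{I_k}$ and $u=N^{-1}\sum_ku_{I_k}$. By (C) and the first property, $[\Delta u]_j\le3$, so $u/3\in\mathcal A_j$. By (9), and since $2\cdot3^{1/4}\le4$, we get $y/4\in\mathcal B_j$. It remains to find such a $y$ with $\|y\|_X\ge1/2$.

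If there is none, iteration gives $\|\sum_{i\le n}e_i\|_X\le2^{-s}n^{1/3}$ for $n=N^s$. Take $l>j$ even and $s=m_l$, so that $n\le n_l$. The second property gives $\|\sum_{i\le n}\varphi_i\|_*\le2m_l$. Hence $\|\sum_{i\le n}\psi_i\|_{X^*}\le(2m_l)^{1/4}n^{2/3}$. Evaluating at $\sum_{i\le n}e_i$ yields $\frac12\le(2m_l)^{1/4}2^{-m_l}$, which is false. ∎

**Proof of Theorem B.** Let $T\in\mathcal L(X)$ and take $g$ from Lemma 7. We claim that $(T-M_g)x_i\to0$ whenever the vectors $x_i\in\mathcal B_i$ are disjoint.

Suppose not. Argue as in Proposition 8, with (10) in place of Lemma 3(c). We obtain $\delta>0$, disjoint vectors $x_i\in\mathcal B_i$, and sets $C_i$ such that $x_i$ vanishes on $C_i$, $\mu(C_i)\to0$ and $\|1_{C_i}Tx_i\|_X>\delta$. By order continuity, we may pass to a subsequence and replace $C_i$ by $C_i\setminus\bigcup_{k>i}C_k$ while keeping this inequality. Thus the $C_i$ are disjoint.

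Choose $\psi_i$ vanishing outside $C_i$, with $\|\psi_i\|_{X^*}<1$ and $\psi_i(Tx_i)>\delta$. Take factorizations as above,
$$|x_i|\le u_i^{1/4}w_i^{1/12},\qquad|\psi_i|\le\varphi_i^{1/4}v_i^{2/3},$$
where $u_i\in\mathcal A_i$ vanishes on $C_i$ and $\varphi_i$ vanishes outside $C_i$. Take $a_i,b_i$ from Proposition 6 and put
$$\lambda_i=a_ib_i,\qquad\alpha_i=a_i^{1/4}\lambda_i^{1/12},\qquad\beta_i=b_i^{1/4}\lambda_i^{2/3}.$$
Then $\sum\alpha_i\beta_i=\sum\lambda_i=1$. By (9), for all signs,
$$\Big\|\sum\pm\alpha_ix_i\Big\|_X\le\varepsilon^{1/4},\qquad\Big\|\sum\pm\beta_i\psi_i\Big\|_{X^*}\le2^{1/4}.$$
Averaging over signs gives $\delta\le(2\varepsilon)^{1/4}\|T\|$, a contradiction for small $\varepsilon$.

The claim and Lemma 9, applied to tails of a disjoint sequence, show that $T-M_g$ is DSS.

The DSS operators form a linear space that is stable under composition on the left, and DSS perturbations preserve the DNS property [GMM, B]. A multiplication operator $M_g$ is DSS only if $g=0$, and it is DNS exactly when $\operatorname{ess\,inf}|g|>0$. This gives uniqueness and the description of the DNS operators.

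If $S$ is DSS, then so is $SM_h$ for $h\in L_\infty$, because $M_h$ preserves disjointness. Hence $T\mapsto g$ is an algebra homomorphism. A projection onto the closed span of an infinite disjoint sequence is not DSS. The proof of Theorem A(2) now shows that no such span is complemented. ∎

## 8. Proof of Theorem C

If $F$ is order continuous, openness is the theorem of [B]. Otherwise $F$ has a closed sublattice that is lattice isomorphic to $\ell_\infty$ [LT, II.1.a.7].

For $k\ge2$ let $\Omega_k=\{\pm e_n^*:n\ge1\}\cup k^{-1}B_{\ell_1}$, with the weak$^*$ topology of $\ell_1=c_0^*$. The product $\Omega=\prod_k\Omega_k$ is compact and metrizable. Evaluation along a dense sequence embeds $C(\Omega)$ as a sublattice of $\ell_\infty$. We may therefore regard $C(\Omega)$ as a closed sublattice of $F$, with an equivalent norm. Define a linear isometry
$$J:\Big(\bigoplus_{k\ge2}c_0\Big)_{\ell_1}\to C(\Omega),\qquad(Jx)(t)=\sum_kt_k(x_k),$$
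and let $H$ be its range. Let $T$ be the quotient map $F\to F/H$ followed by an isometric embedding into some $\ell_\infty(\Gamma)$.

*$T$ is DNS.* Otherwise $T$ maps a normalized disjoint sequence to a null sequence [GMM]. Then there are unit vectors $x^n$ with
$$\big\||Jx^n|\wedge|Jx^m|\big\|_\infty\to0\qquad(n,m\to\infty,\ n\ne m).\tag{11}$$
For any two unit vectors in a normed space, some functional of norm at most $1$ has modulus at least $1/3$ on both: use one of the two norming functionals or their average. Evaluating at a point of $\Omega$ whose only nonzero coordinate lies in $k^{-1}B_{\ell_1}$ shows that the norm in (11) is at least $\min(\|x^n_k\|,\|x^m_k\|)/(3k)$. Hence $x^n_k\to0$ as $n\to\infty$, for each $k$.

Given $n$, choose $q$ with $\sum_{k>q}\|x^n_k\|\le1/4$, and then $m>n$ with $\sum_{k\le q}\|x^m_k\|\le1/4$. Choose $t\in\Omega$ so that $t_k$ norms $x^n_k$ for $k\le q$ and norms $x^m_k$ for $k>q$. Both $(Jx^n)(t)$ and $(Jx^m)(t)$ are at least $1/2$. This contradicts (11).

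*$T$ is a limit of operators that are not DNS.* Fix $k$. Let $h_n(t)=\pm1$ if $t_k=\pm e_n^*$, and $h_n(t)=0$ otherwise. The points $\pm e_n^*$ are isolated in $\Omega_k$, so the $h_n$ are continuous and disjoint. For $x\in c_0$, placed in the $k$-th summand,
$$\Big\|\sum_nx(n)h_n-Jx\Big\|_\infty\le\|x\|/k.$$
Thus $T$ has norm at most $C/k$ on the closed span of $(h_n)$, with $C$ independent of $k$. Since $\ell_\infty(\Gamma)$ is injective, this restriction extends to an operator $S_k$ on $F$ with $\|S_k\|\le C/k$. The operator $T-S_k$ vanishes on every $h_n$, so it is not DNS, and $T-S_k\to T$. ∎

## References

[AA] F. Albiac, J. L. Ansorena, *Unconditional structure of Banach spaces with few operators*, arXiv:2603.07324.

[AD] S. A. Argyros, I. Deliyanni, *Examples of asymptotic $\ell_1$ Banach spaces*, Trans. Amer. Math. Soc. 349 (1997).

[AF] S. A. Argyros, V. Felouzis, *Interpolating hereditarily indecomposable Banach spaces*, J. Amer. Math. Soc. 13 (2000).

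[B] E. Bilokopytov, *Disjointly non-singular operators on order continuous Banach lattices complement the unbounded norm topology*, arXiv:2101.06566.

[C] A. P. Calderón, *Intermediate spaces and interpolation, the complex method*, Studia Math. 24 (1964).

[CKT] P. G. Casazza, N. J. Kalton, L. Tzafriri, *Decompositions of Banach lattices into direct sums*, Trans. Amer. Math. Soc. 304 (1987).

[CR] M. Cwikel, S. Reisner, *Interpolation of uniformly convex Banach spaces*, Proc. Amer. Math. Soc. 84 (1982).

[DFJP] W. J. Davis, T. Figiel, W. B. Johnson, A. Pełczyński, *Factoring weakly compact operators*, J. Funct. Anal. 17 (1974).

[FHSTT] J. Flores, F. L. Hernández, E. Spinu, P. Tradacete, V. G. Troitsky, *Disjointly homogeneous Banach lattices: duality and complementation*, J. Funct. Anal. 266 (2014).

[FHT] J. Flores, F. L. Hernández, P. Tradacete, *Disjointly homogeneous Banach lattices and applications*, arXiv:1509.01499.

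[G] W. T. Gowers, *A solution to Banach's hyperplane problem*, Bull. London Math. Soc. 26 (1994).

[GM1] W. T. Gowers, B. Maurey, *The unconditional basic sequence problem*, J. Amer. Math. Soc. 6 (1993).

[GM2] W. T. Gowers, B. Maurey, *Banach spaces with small spaces of operators*, Math. Ann. 307 (1997).

[GMM] M. González, A. Martínez-Abejón, A. Martinón, *Disjointly non-singular operators on Banach lattices*, J. Funct. Anal. 280 (2021).

[HMST] D. de Hevia, G. Martínez-Cervantes, A. Salguero-Alarcón, P. Tradacete, *A negative solution to the complemented subspace problem in Banach lattices*, arXiv:2310.02196.

[HT] D. de Hevia, P. Tradacete, *Complemented subspaces of Banach lattices*, arXiv:2505.24084.

[JP] B. E. Johnson, S. K. Parrott, *Operators commuting with a von Neumann algebra modulo the set of compact operators*, J. Funct. Anal. 11 (1972).

[Lo] G. Ya. Lozanovskii, *On some Banach lattices*, Siberian Math. J. 10 (1969).

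[LT] J. Lindenstrauss, L. Tzafriri, *Classical Banach Spaces I, II*, Springer, 1977, 1979.

[MR] B. Maurey, H. P. Rosenthal, *Normalized weakly null sequence with no unconditional subsequence*, Studia Math. 61 (1977).

[PS] G. Plebanek, A. Salguero-Alarcón, *The complemented subspace problem for $C(K)$-spaces: a counterexample*, Adv. Math. 426 (2023).

[S] T. Schlumprecht, *An arbitrarily distortable Banach space*, Israel J. Math. 76 (1991).
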